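\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ind}{\mathbf 1}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathbf M}
\newcommand{\E}{\mathbf E}
\newcommand{\m}{\mathfrak m}
\newcommand{\NXY}{\|\ind_X\B\ind_Y\|}

\title[Nonlinear uncertainty at a single scale]{Nonlinear uncertainty principle under single-scale assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cohen and Dyatlov proved an uncertainty principle for Fourier integral operators on $\mathbb R$ with a nonlinear phase, under three branching assumptions and with inexplicit exponents. We remove one assumption, impose each of the other two at a single scale, and give explicit exponents. The amount of branching that we require is optimal up to a constant factor. For regular sets of dimension $\frac12$ the same argument gives every exponent below $\frac1{16}$. Hence convex co-compact hyperbolic surfaces with $\delta=\frac12$ have an essential spectral gap of every size below $\frac1{16}$; the previous value was $\frac1{40}$. In place of a projection theorem, the proof uses a cancellation argument of Dolgopyat type.
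\end{abstract}

\maketitle

\section{Introduction}

This paper is about the oscillatory integral operators
\begin{equation}\label{e:B}
\B f(x)=(2\pi h)^{-\frac12}\int_{\mathbb R}e^{\frac ih\Theta(x,y)}\chi(x,y)f(y)\,dy,\qquad 0<h\le1,
\end{equation}
where $\mathcal U\subset\mathbb R^2$ is open, $\Theta\in C^\infty(\mathcal U;\mathbb R)$, and $\chi\in C^\infty_{\mathrm c}(\mathcal U)$. We always assume that
\begin{equation}\label{e:phase}
\partial_x\partial_y\Theta\ne0,\qquad
\partial_x\partial_y\log|\partial_x\partial_y\Theta|\ne0\qquad\text{on }\mathcal U.
\end{equation}
The second inequality is the \emph{nonlinear phase condition} of Cohen--Dyatlov~\cite{CD}. It excludes the Fourier transform, and it holds for the phase associated to hyperbolic surfaces.

Let $X,Y\subset\mathbb R$ be Borel sets. The $L^2\to L^2$ norm $\NXY$ is bounded by $C\min(1,\sqrt{|X||Y|/h})$, which gives no decay when $|X||Y|\sim h$. Write $\M_r(Y)$ for the supremum of $|Y\cap I|$ over intervals $I$ of length $r$, and $Y(r)$ for the $r$-neighborhood of $Y$. According to~\cite[Theorem~1.1]{CD}, for each $\zeta\in(0,0.1]$ there is an inexplicit $\beta>0$ such that $\NXY\le Ch^\epsilon$ whenever $0<\epsilon\le0.1\beta$, $|Y|\le\m_Y$, $|X|\m_Y\le C_0h^{1-\epsilon}$, and
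\begin{align}
\label{e:CD1}\M_{|Y(h^{1/2})|}(Y)&\le C_0h^\zeta\m_Y,\\
\label{e:CD2}\M_{h^\beta}(Y)&\le C_0h^{33\epsilon}\m_Y,\\
\label{e:CD3}\M_r(Y)&\le C_0r^{1-\zeta}h^{\zeta-\beta}\quad\text{for all }r\in[h,h^{1/2}].
\end{align}

\subsection{Statement of the results}

Our main theorem dispenses with~\eqref{e:CD1} and needs~\eqref{e:CD3} for just one value of $r$.

\begin{theorem}\label{t:main}
Let $\B$ satisfy~\eqref{e:B}--\eqref{e:phase}, and let
\begin{equation}\label{e:param}
0<\eta\le\sigma,\qquad \sigma^2\le10^{-7}\eta,\qquad 0<\epsilon\le10^{-7}\eta^2.
\end{equation}
Suppose that $X,Y\subset\mathbb R$ and $C_0,\m_X,\m_Y>0$ satisfy
\begin{gather}
\label{e:H0}|X|\le\m_X,\qquad|Y|\le\m_Y,\qquad\m_X\m_Y\le C_0h^{1-\epsilon},\\
\label{e:H1}\M_{h^\sigma}(Y)\le C_0h^{33\epsilon}\m_Y,
\end{gather}
and at least one of the two inequalities
\begin{equation}\label{e:H2}
\M_{h^\sigma}(X)\le C_0h^\eta\m_X,\qquad\M_{h^{1-\sigma}}(Y)\le C_0h^{1-\sigma+\eta}.
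\end{equation}
Then
\[
\NXY\le Ch^\epsilon.
\]
The constant $C$ is determined by $C_0,\sigma,\eta,\epsilon,\mathcal U,\operatorname{supp}\chi$, finitely many derivatives of $\Theta,\chi$, and lower bounds for the absolute values of the two functions in~\eqref{e:phase}.
\end{theorem}

Some comments on the assumptions:
\begin{itemize}
\item Theorem~\ref{t:main} implies~\cite[Theorem~1.1]{CD} without the assumption~\eqref{e:CD1}, and with $\beta=10^{-23}\zeta^4$. Indeed, put $\sigma=10^{-8}\zeta$ and $\eta=\zeta\sigma/2$. Then~\eqref{e:param} holds, \eqref{e:CD2} gives~\eqref{e:H1}, and~\eqref{e:CD3} with $r=h^{1-\sigma}$ gives the second inequality in~\eqref{e:H2}.
\item The progressions $Y=[0,1]\cap(h^\alpha\mathbb Z+[0,h])$ with $\frac12\le\alpha<1$ violate~\eqref{e:CD1}. Theorem~\ref{t:main} covers every $\alpha\in(0,1)$, with $\sigma=\eta=\min(\alpha,1-\alpha,10^{-7})$ and any $X$ such that $|X||Y|\le h^{1-\epsilon}$.
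\item Neither~\eqref{e:H1} nor~\eqref{e:H2} can be omitted. To see this, let one of the sets be an interval of length $\sim1$ and the other an interval of length $\sim h$.
\end{itemize}
The requirement $\eta\gtrsim\sigma^2$ has the right order of magnitude:

\begin{proposition}\label{p:sharp}
Let $\Theta=xy+x^2y^2$ on $\mathcal U=(-\frac14,\frac14)^2$, so that~\eqref{e:phase} holds, and let $\chi=1$ near the origin. Let $0<\sigma<1$ and $0<\eta<\sigma^2/2$. Along a sequence $h\to0$ there are sets $X=Y$ of measure $\m_X=\m_Y\sim h^{1/2}$ which satisfy both inequalities~\eqref{e:H2} with a fixed $C_0$, and for which $\NXY$ is bounded away from $0$.
\end{proposition}

These sets also satisfy~\eqref{e:H0} and~\eqref{e:H1} for all $\epsilon\le\eta/33$.

For sets which are regular at all scales the proof gives a much larger exponent. Denote by $|X|_r$ the least number of intervals of length $r$ which cover $X$, and put
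\[
\beta(\delta):=\tfrac34\big(\tfrac12-\delta\big)+\tfrac18\min(\delta,1-\delta),\qquad\text{so that }\beta(\tfrac12)=\tfrac1{16}.
\]

\begin{theorem}\label{t:reg}
Let $\B$ satisfy~\eqref{e:B}--\eqref{e:phase} and let $0<\delta<1$. Suppose that
\begin{equation}\label{e:reg}
|X\cap I|_r,\ |Y\cap I|_r\le C_0(|I|/r)^\delta\quad\text{for all intervals $I$ and }h\le r\le|I|\le1.
\end{equation}
Then $\NXY\le Ch^\beta$ for every $\beta<\beta(\delta)$, where $C$ depends only on $C_0,\delta,\beta,\Theta,\chi$.
\end{theorem}

Condition~\eqref{e:reg} holds for $\delta$-dimensional Ahlfors--David regular sets. We have $\beta(\delta)>\max(0,\frac12-\delta)$ exactly when $\frac13<\delta<\frac47$.

\begin{corollary}\label{c:gap}
Consider a convex co-compact hyperbolic surface whose limit set has dimension $\delta\in(\frac13,\frac47)$. For each $\beta<\beta(\delta)$, its Selberg zeta function has finitely many zeros in $\{\operatorname{Re}s>\frac12-\beta\}$.
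\end{corollary}

We do not know whether $\eta^2$ can be replaced by $\eta$ in~\eqref{e:param}, and we do not claim that $\beta(\delta)$ is optimal. For surfaces, Jakobson--Naud~\cite{JN} conjecture a gap of size $\frac12(1-\delta)$.

\subsection{Earlier work and the method}

Additive energy was first used for fractal uncertainty principles by Dyatlov--Zahl~\cite{DZ}. Bourgain--Dyatlov obtained a gap for every convex co-compact surface~\cite{BD18}, and an inexplicit improvement over $\frac12-\delta$ depending only on $\delta\le\frac12$~\cite{BD17}. The closest result to Theorem~\ref{t:reg} is due to Cohen--Dyatlov~\cite{CD2} and uses the two-ends Furstenberg theorem of O'Regan--Wu--Yi~\cite{OWY}. Its first version gives the exponent $\frac78(\frac12-\delta)+\frac1{32}\delta$ for $\frac25<\delta<\frac{14}{27}$, which is $\frac1{64}$ at $\delta=\frac12$. The revised version raises the value at $\delta=\frac12$ to $\frac1{40}$.

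From~\cite{CD,CD2} we take the idea of passing, by an $L^4$ estimate, to the energy of the projections $(y_1,y_2)\mapsto\partial_x\Theta(x,y_1)+\partial_x\Theta(x,y_2)$. We combine it with a Whitney decomposition as in~\cite{TVV}. In~\cite{CD} the energy is bounded using Shmerkin's projection theorem~\cite{Sh}. We instead follow the energy from one scale to the next, splitting it into high and low frequencies as in Guth--Solomon--Wang~\cite{GSW}. The main new step is Lemma~\ref{l:cancel}. It says roughly that the high frequencies at scale $h^t$ are negligible if, for many $s$, a fiber of the projection branches at scale $h^s$ while $X$ branches at scale $h^{t-s}$. The cancellation comes from Dolgopyat's method on trees, as developed by Dyatlov--Jin~\cite{DJ}. Theorem~\ref{t:main} then becomes a statement about sums of sets of scales. The analysis of the scales at which a set branches goes back to Bourgain~\cite{Bo03,Bo10}.

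For regular sets of dimension $\frac12$ our energy bound is optimal. Optimal projection theorems under regularity assumptions were obtained earlier, by other methods, by Orponen~\cite{Or} and Orponen--Shmerkin~\cite{OS}; the latter paper also describes a more general result of Cohen--Shmerkin--Wang--Zakharov. We do not use these theorems.

\section{Uniform sets and branching functions}

Let $L$ be a large power of $2$, let $n$ be a large multiple of $10$, and put $h=L^{-n}$. We write $o(1)$ for a quantity which becomes arbitrarily small, uniformly in all sets and measures involved, when first $L$ and then $n$ is taken large. Constants $C,c$ are independent of $L$ and $n$, while $C_L$ may depend on $L$. Thus $C^n$, $n^{C_L}$ and $L^{\sqrt n}$ are all $h^{-o(1)}$.

\subsection{Uniform sets}

A \emph{cell of level} $k\ge0$ is an interval $L^{-k}[i,i+1)\subset[0,1)$. Its \emph{children} are the cells of level $k+1$ inside it. For $k<0$ the only cell is $[0,1)$. A \emph{square of level} $k$ is a product of two cells of level $k$. A \emph{grid scale} is an element of $\frac1n\mathbb Z\cap[0,1]$.

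\begin{definition}
A nonempty union $X$ of cells of level $n$ is \emph{uniform} if, for each $k<n$, all cells of level $k$ meeting $X$ have the same number $N_X(k)$ of children meeting $X$. In particular $N_X(k)=1$ for $k<0$. We put
\[
d_X(s):=\ind_{[0,1)}(s)\log_LN_X(\lfloor ns\rfloor)\in[0,1],\qquad g_X(t):=\int_0^td_X(s)\,ds.
\]
\end{definition}

For a grid scale $t$, the set $X$ is divided equally among $h^{-g_X(t)}$ cells of length $h^t$. Their union $X_t$ has measure $h^{t-g_X(t)}$. We denote by $\mu_X$ the normalized Lebesgue measure on $X$.

The following pigeonholing is standard; compare~\cite[\S2]{Bo10} and~\cite[\S2]{CD}.

\begin{lemma}\label{l:decomp}
Every union of cells of level $n$ is a disjoint union of at most $h^{-o(1)}$ uniform sets.
\end{lemma}

\begin{proof}
For $k=n-1,\dots,0$ in turn, sort the surviving cells of level $k$ by the dyadic range $[2^i,2^{i+1})$ of their number of surviving children. Keep the class with the largest surviving measure, and keep exactly $2^i$ children of each of its cells. This produces a uniform subset with at least a fraction $(4\log_2L)^{-n}$ of the measure. Remove it and repeat. There are at most $L^n$ cells, so nothing is left after $(4\log_2L)^nn\log L+1=h^{-o(1)}$ rounds.
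\end{proof}

\subsection{A growth lemma}

We use the Kneser--Pollard inequality in the form~\cite[Theorem~1.1]{Tao}. If $\varphi,\psi$ are functions on $\mathbb R/\ell\mathbb Z$ with values in $[0,1]$, and $0\le\theta\le\min(\int\varphi,\int\psi)$, then
\begin{equation}\label{e:pollard}
\int\min(\varphi*\psi,\theta)\ge\theta\min\Big(\ell,\int\varphi+\int\psi-\theta\Big).
\end{equation}
This is stated in~\cite{Tao} for indicator functions. The general case follows by approximating first $\varphi$ and then $\psi$, in the weak-$*$ sense, by indicator functions with the same integral.

\begin{lemma}\label{l:growth}
Put $c_0=10^{-4}$ and let $0<\eta\le\sigma$, $\sigma^2\le c_0\eta$. Let $\varphi,\psi:\mathbb R\to[0,1]$ be supported in $[0,\infty)$ and $[0,\sigma]$ respectively. Suppose that
\[
\int_0^\sigma\varphi\ge\eta,\qquad\int\psi\ge\eta,\qquad E:=\int_0^{1/2}(1-\varphi)(\varphi*\psi)\le c_0\eta^2.
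\]
Then $\int_0^{1/2}(1-\varphi)\le0.01$.
\end{lemma}

\begin{proof}
1. Note that $\sigma\le c_0$. After multiplying $\psi$ by a constant we have $\int\psi=\eta$. Put $T=\frac12-\sigma$ and
\[
e(u):=\int_0^T\varphi(s)(1-\varphi(s+u))\,ds,\qquad\text{so that}\quad\int e\psi\le E.
\]
Choose $u_0$ such that $\psi_0:=\psi\ind_{[0,u_0]}$ has integral $\eta/2$. There is $\ell\in[u_0,\sigma]$ with $e(\ell)\le2E/\eta$, and $\ell\ge\eta/2$ because $\psi\le1$.

There is also $s_0\in[0,\sigma]$ with $\int_{s_0}^{s_0+\ell}\varphi\ge\eta/4$. Otherwise we would have $\int(1-\varphi(s+u))\psi_0(u)\,du\ge\eta/4$ for every $s\in[0,\sigma]$, and integrating against $\varphi(s)$ would give $E\ge\eta^2/4$.

\noindent 2. Put $W_i=[s_0+i\ell,s_0+(i+1)\ell)$ and $a_i=\int_{W_i}\varphi$. Let $\varphi_i$ be the function on $\mathbb R/\ell\mathbb Z$ which equals $\varphi$ on $W_i$. Assume that $W_{i+1}\subset[0,T]$. If $s\in W_i$ and $u\in[0,\ell]$, then $t=s+u$ lies in $W_{i+1}$ or in $W_i$. In the first case $1-\varphi_{i+1}(t)=1-\varphi(t)$. In the second case
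\[
1-\varphi_{i+1}(t)\le(1-\varphi(t))+\varphi(t)(1-\varphi(t+\ell)).
\]
Therefore, on the circle,
\[
\int(1-\varphi_{i+1})(\varphi_i*\psi_0)\le E+\tfrac12\eta\,e(\ell)\le2E.
\]
Suppose that $a_i\ge\eta/4$, and apply~\eqref{e:pollard} to $\varphi_i,\psi_0$ with $\theta=\eta/8$. Its left-hand side is at most $\theta a_{i+1}+2E$. Hence
\[
a_{i+1}\ge\min(\ell,a_i+\tfrac38\eta)-16c_0\eta\ge\min\big((1-32c_0)\ell,\ a_i+\tfrac14\eta\big).
\]
By induction, $a_i\ge(1-32c_0)\ell$ whenever $i\ge4\ell/\eta$ and $W_i\subset[0,T]$. These intervals cover $[0,\frac12]$ except for a set of measure at most $4\sigma+4\sigma^2/\eta\le8c_0$. Thus $\int_0^{1/2}(1-\varphi)\le24c_0$.
\end{proof}

\section{The uncertainty principle}

\subsection{Basic properties}

\subsubsection{Reductions}

By a partition of unity and affine changes of variables, we may assume that $\Theta\in C^\infty([0,1]^2)$, $\chi\in C^\infty_{\mathrm c}((0,1)^2)$, and $X,Y\subset[0,1)$. The hypotheses of both theorems pass to subsets and survive these changes with a different $C_0$. With $\lambda:=\partial_x\partial_y\Theta$, we then have on $[0,1]^2$
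\begin{equation}\label{e:lambda}
C^{-1}\le\frac{\lambda(x,y)}{\lambda(x,y')}\le C,\qquad C^{-1}\le\big|\partial_x\partial_y\log|\lambda|\big|\le C.
\end{equation}
Multiplying $h$ and $\Theta$ by a common factor in $[1,L^{10})$ changes $\B$ by a constant factor and does not affect~\eqref{e:lambda}. So we may take $h=L^{-n}$ as in \S2, with $n$ large. The phase enters the constants $C$ below only through~\eqref{e:lambda}; all other dependence on $\Theta,\chi$ goes into $C_L$. The adjoint $\B^*$ satisfies the same assumptions as $\B$.

\subsubsection{Volume bounds}

By~\cite[Lemma~3.4]{CD}, for every $r\in[h,1]$,
\begin{equation}\label{e:vol}
\NXY^2\le C_Lh^{-1}\M_r(X)\,|Y(h/r)|,
\end{equation}
and likewise with $X$ and $Y$ exchanged. (Let $\chi_Y$ be a cutoff equal to $1$ on $Y$ and adapted to $Y(h/r)$. Two integrations by parts bound the kernel of $\B\chi_Y^2\B^*$ by $C_Lh^{-1}|Y(h/r)|(1+|x-x'|/r)^{-2}$, and Schur's test applies.)

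For uniform sets $X,Y$, put
\[
V(t):=\int_0^t\big(1-d_X(1-s)-d_Y(s)\big)\,ds=t-g_X(1)+g_X(1-t)-g_Y(t).
\]
Then $|X||Y|=h^{1+V(1)}$, and the two forms of~\eqref{e:vol} give
\begin{equation}\label{e:volV}
\NXY^2\le h^{\max(V(t),\,V(1)-V(t))-o(1)}\quad\text{for all }t\in[0,1].
\end{equation}

\subsubsection{An example}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
This proof does not use the conventions on $L,n$. Fix a large integer $k$ and then a small $\gamma>0$; constants may depend on both. For an integer $q\to\infty$ put $M=q^{k+1}$, $2\pi h=M^{-k}$, and
\[
X=Y:=\Big\{\sum_{i=1}^ka_iM^{-i}\colon a_i\in\mathbb Z\cap[0,\gamma q^i]\Big\}+[0,\gamma h].
\]
This set consists of $\sim q^{k(k+1)/2}\sim h^{-1/2}$ intervals, so $|X|\sim h^{1/2}$. It shrinks to the origin as $q\to\infty$.

If $x,y$ are left endpoints of these intervals, then $\Theta(x,y)=\sum_{i\le4k}c_iM^{-i}$ with integers $0\le c_i\le C_k\gamma q^i$, where $C_k$ depends only on $k$. The terms with $i\le k$ lie in $2\pi h\mathbb Z$. For $i>k$ we have $q^iM^{-i}\le M^{-k}$. Hence $\operatorname{Re}e^{i\Theta/h}\ge\frac12$ on $X\times Y$ if $\gamma$ is small. Testing on the function $\ind_Y$ gives $\NXY\gtrsim h^{-1/2}|X|\sim1$.

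Put $j=\lfloor\sigma k\rfloor$. An interval of length $h^\sigma\le M^{-j}$ meets $O(1)$ of the $\sim q^{j(j+1)/2}$ equal parts of $X$ obtained by fixing $a_1,\dots,a_j$. The density of $X$ in an interval of length $h^{1-\sigma}\gtrsim M^{j-k}$ is $\lesssim\prod_{k-j<i\le k}q^i/M=q^{-j(j+1)/2}$. Thus~\eqref{e:H2} holds with the exponent $\frac{j(j+1)}{2k(k+1)}$, which exceeds $\eta$ for large $k$.
\end{proof}

\subsection{Reduction to an energy estimate}

\subsubsection{The energy estimate}\label{s:energy}

Let $X,Y$ be uniform. A \emph{Whitney pair} consists of two dyadic intervals $J_1,J_2\subset[0,1)$ of the same length $r\ge h$, at distance $r$ or $2r$ from each other. Fix such a pair, and let $b$ be the grid scale with $h^b/L<r\le h^b$. Assume that $K:=(Y\cap J_1)\times(Y\cap J_2)$ is nonempty. Fix $y_0\in J_1$ and define
\[
G(x,z):=\frac{\partial_x\Theta(x,y_1)+\partial_x\Theta(x,y_2)}{\lambda(x,y_0)},\qquad z=(y_1,y_2)\in J_1\times J_2.
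\]
For a finite measure $\nu$ on $K$ and a grid scale $t\in[b,\frac{1+b}2]$, put
\[
\E_t(\nu):=\int(\nu\times\nu)\big\{(z,z')\colon|G(x,z)-G(x,z')|\le h^t\big\}\,d\mu_X(x).
\]
Let $D(t)$ be the largest number such that, for all $\nu$,
\begin{equation}\label{e:D}
\E_t(\nu)\le h^{D(t)-g_Y(t)+g_Y(b)}\sum_Q\nu(Q)^2,
\end{equation}
where $Q$ runs over the squares of level $nt$. A fiber of $G(x,\cdot)$ meets $O(h^{g_Y(b)-g_Y(t)})$ of these squares within $K$, so $D(t)$ is the gain over the trivial bound. We estimate it in terms of the \emph{overlap function}
\[
R(t):=\int_b^t\min\big(d_Y(s),\,d_X(t-s-b+\tfrac3n)\big)\,ds.
\]

\begin{proposition}[Energy estimate]\label{p:energy}
Let $t\in[b,\frac{1+b}2]$ be a grid scale. For every $\varrho\ge0$ and every grid scale $s\in[b,t)$,
\begin{align}
\label{e:Da}D(t)&\ge\min\Big(\varrho,\ \int_{[b,t]\cap\{R\ge\varrho\}}(1-d_Y)\Big)-o(1),\\
\label{e:Db}D(t)&\ge\inf_{b\le t'\le t}\Big(R(t')+\int_{t'}^t(1-d_Y)\Big)-o(1),\\
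\label{e:Dc}D(t)&\ge\min\big(g_Y(s),\ g_X(t-s-b)-g_Y(t)\big)-g_Y(b)-o(1).
\end{align}
In particular, $D(t)\ge-o(1)$.
\end{proposition}

The proof is in \S\ref{s:proof-energy}. We will often use the following consequence of the Cauchy--Schwarz inequality on a grid of step $\rho$. If $\mu$ is a finite measure on $\mathbb R$ and $E_\rho:=(\mu\times\mu)\{|w-w'|\le\rho\}$, then for $A\ge1$
\begin{equation}\label{e:doubling}
E_{A\rho}\le CAE_\rho,\qquad\iint\Big(1+\frac{|w-w'|}\rho\Big)^{-2}d\mu(w)\,d\mu(w')\le CE_\rho.
\end{equation}

\subsubsection{A bilinear $L^4$ estimate}

\begin{lemma}\label{l:L4}
Let $X,Y$ be uniform and let $b_0\le\frac12$ be a grid scale. There are a grid scale $b\ge b_0$ and a function $D$ satisfying~\eqref{e:Da}--\eqref{e:Dc} such that, for all grid scales $t\in[b,\frac{1+b}2]$,
\begin{equation}\label{e:L4}
\NXY^4\le h^{2V(1)-V(t)+V(b)+2(g_Y(b)-g_Y(b_0))+D(t)-o(1)}.
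\end{equation}
\end{lemma}

\begin{proof}
1. Let $f$ be supported in $Y$ and write $f_J=\ind_Jf$. By Cauchy--Schwarz, $|\B f|^2\le h^{-g_Y(b_0)}\sum_J|\B f_J|^2$, where $J$ runs over the cells of length $h^{b_0}$. Each $J\times J$ is a disjoint union of products $J_1\times J_2$, where $(J_1,J_2)$ is either a Whitney pair or a pair of equal or adjacent cells of length $h$. There are $h^{-o(1)}$ possible lengths, and each interval belongs to $O(1)$ pairs. Let $A(J_1,J_2)$ be the best constant in
\[
\int_X|\B f_{J_1}\,\B f_{J_2}|\le A(J_1,J_2)\,\|f_{J_1}\|_2\|f_{J_2}\|_2.
\]
Then $\NXY^2\le h^{-g_Y(b_0)-o(1)}\max A(J_1,J_2)$. Fix a pair at which the maximum is attained. It suffices to prove that
\begin{equation}\label{e:A}
A(J_1,J_2)^2\le C_Lh^{2V(1)-V(t)+V(b)+2g_Y(b)+D(t)}.
\end{equation}
If the pair consists of equal or adjacent cells, then $A(J_1,J_2)\le C_L|X|$. This is~\eqref{e:A} with $b=t=1$ and $D(1):=0$. So assume that we have a Whitney pair, and use the notation of \S\ref{s:energy}.

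\noindent 2. Put $\Psi(x,z)=\Theta(x,y_1)+\Theta(x,y_2)-2\Theta(x,y_0)$ and
\begin{align*}
F(x)&:=e^{-\frac{2i}h\Theta(x,y_0)}\B f_{J_1}(x)\,\B f_{J_2}(x)\\
&\phantom{:}=h^{-1}\int_Ke^{\frac ih\Psi(x,z)}a(x,z)f(y_1)f(y_2)\,dz.
\end{align*}
The $x$-derivatives of $a$ are bounded, and those of $\Psi$ are $O(r)$. So $(h/r)F'$ has the same form as $F$, with another such amplitude. Put $d\nu=\ind_K|f(y_1)f(y_2)|\,dz$.

Let $I$ be a cell of length $h^{1-t}$ and let $x_0\in I$. Expand $\int\chi_I|F|^2\,dx$, where $\chi_I$ is a bump function adapted to $I$. The resulting phase is $(\Psi(x,z)-\Psi(x,z'))/h$, and its derivative at $x_0$ equals $\lambda(x_0,y_0)(G(x_0,z)-G(x_0,z'))/h$. Since $t\le\frac{1+b}2$ we have $r|I|^2\le h$. Hence the Taylor remainder of the phase after the linear term can be absorbed in the amplitude, whose $i$-th derivative remains $O(|I|^{-i})$ for $i\le2$. Integrating by parts twice, and treating $F'$ in the same way, we get
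\[
\int_I|F|^2+\Big|\frac hrF'\Big|^2\le C_Lh^{-2}|I|\iint\big(1+h^{-t}|G(x_0,z)-G(x_0,z')|\big)^{-2}d\nu(z)\,d\nu(z').
\]
Average over $x_0\in X\cap I$, sum over the cells $I$ meeting $X$, and use~\eqref{e:doubling}. The result is
\[
\int_{X_{1-t}}|F|^2+\Big|\frac hrF'\Big|^2\le C_Lh^{-2}|X_{1-t}|\,\E_t(\nu).
\]

\noindent 3. On a cell of length $h^{1-b}\le h/r$, the supremum of $|F|^2$ is at most $C$ times the average of $|F|^2+|(h/r)F'|^2$. Also $X_{1-b}\subset X_{1-t}$. Thus
\[
\Big(\int_X|F|\Big)^2\le|X|\int_X|F|^2\le C_Lh^{-2}|X|\,\frac{|X|}{|X_{1-b}|}\,|X_{1-t}|\,\E_t(\nu).
\]
Here $|X|/|X_{1-b}|=h^{V(b)+g_Y(b)}$. By Cauchy--Schwarz, the sum in~\eqref{e:D} is at most $h^{2(1-g_Y(1)+g_Y(t))}\|f_{J_1}\|_2^2\|f_{J_2}\|_2^2$. Adding up the exponents and using
\[
2V(1)-V(t)=2-t-g_X(1)-g_X(1-t)-2g_Y(1)+g_Y(t),
\]
we obtain~\eqref{e:A}.
\end{proof}

\subsubsection{Regular sets}

\begin{proof}[Proof of Theorem~\ref{t:reg}]
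By~\eqref{e:reg}, each cell of level $k<n$ has at most $N:=\min(L,\lceil2C_0L^\delta\rceil)$ children meeting $X$, and similarly for $Y$. Adding cells, we may assume that $X,Y$ are uniform with $d_X=d_Y=\log_LN=\delta+o(1)$ on $[0,1)$. Then $V(t)=(1-2\delta)t+o(1)$. Apply Lemma~\ref{l:L4} with $b_0=0$, and put $\delta_*=\min(\delta,1-\delta)$.

Suppose that $b\le\frac12$, and take $t=\frac12$. Since $R(t')\ge\delta\max(t'-2b,0)-o(1)$, the estimate~\eqref{e:Db} gives $D(\frac12)\ge\delta_*(\frac12-2b)-o(1)$. Up to $o(1)$, the exponent in~\eqref{e:L4} is therefore at least
\[
(1-2\delta)(\tfrac32+b)+2\delta b+\delta_*(\tfrac12-2b)=4\beta(\delta)+(1-2\delta_*)b\ge4\beta(\delta).
\]
If $b>\frac12$, take $t=b$. The exponent is then at least $2(1-2\delta)+\delta\ge4\beta(\delta)$, again up to $o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gap}]
Let $\Lambda\subset\mathbb R/2\pi\mathbb Z$ be the limit set. The phase $\Theta(x,y)=2\log|2\sin\frac{x-y}2|$ satisfies~\eqref{e:phase} off the diagonal. By~\cite[Theorem~3]{DZ}, used as in~\cite[\S1]{CD2}, it is enough to find for each $\beta<\beta(\delta)$ some $\rho<1$ such that $\NXY=O(h^\beta)$ for $X=Y=\Lambda(C'h^\rho)$, all fixed $C'$, and all $\chi$ supported off the diagonal. The set $\Lambda$ is Ahlfors--David regular~\cite[\S14.1]{Bor}, so $\Lambda(h)$ satisfies~\eqref{e:reg}. The set $\Lambda(C'h^\rho)$ is covered by $O(h^{\rho-1})$ translates of $\Lambda(h)$. Theorem~\ref{t:reg} and the triangle inequality give the required bound if $2(1-\rho)<\beta(\delta)-\beta$.
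\end{proof}

\subsubsection{General sets}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We take $L$ and $n$ so large that all $o(1)$ terms are negligible compared with $\epsilon$. This also lets us round $\sigma$ to a grid scale where needed.

\noindent 1. Let $\widetilde X$ be the union of the cells $I$ of length $h$ with $|X\cap I|\ge h^{1+2\epsilon}$, and define $\widetilde Y$ similarly. By~\eqref{e:vol} with $r=h$, the sets $X\setminus\widetilde X$ and $Y\setminus\widetilde Y$ contribute at most $C_Lh^\epsilon$ to the norm. Passing from $X$ to $\widetilde X$ increases $|X|$, and $\M_r(X)$ for $r\ge h$, by a factor at most $3h^{-2\epsilon}$; the same holds for $Y$. By Lemma~\ref{l:decomp}, it suffices to bound the norm by $h^{1.01\epsilon}$ for any uniform subsets of $\widetilde X,\widetilde Y$. From now on $X,Y$ denote such subsets, and we assume for contradiction that $\NXY>h^{1.01\epsilon}$.

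From~\eqref{e:H0} and~\eqref{e:volV} we get $V(1)\ge-5\epsilon-o(1)$ and
\begin{equation}\label{e:Vsmall}
-7.1\epsilon\le V(t)\le2.1\epsilon,\qquad V(1)-V(t)\le2.1\epsilon\qquad\text{for all }t\in[0,1].
\end{equation}
Since $|X|\le3h^{-2\epsilon}\m_X$, we have $\m_Y\le C_Lh^{1-3\epsilon}/|X|=C_Lh^{-3\epsilon-V(1)}|Y|$. So~\eqref{e:H1} gives $g_Y(\sigma)\ge28\epsilon-V(1)-o(1)$. In the same way, the first inequality in~\eqref{e:H2} gives $g_X(\sigma)\ge\eta-5\epsilon-V(1)-o(1)$. The second inequality in~\eqref{e:H2} gives
\[
\eta-2\epsilon-o(1)\le\int_{1-\sigma}^1(1-d_Y)=V(1)-V(1-\sigma)+g_X(\sigma).
\]
In either case
\begin{equation}\label{e:gstart}
g_Y(\sigma)\ge25\epsilon,\qquad g_X(\sigma)\ge\eta-8\epsilon.
\end{equation}
Finally, by~\eqref{e:L4} and~\eqref{e:Vsmall}, the objects provided by Lemma~\ref{l:L4} satisfy
\begin{equation}\label{e:Dsmall}
2\big(g_Y(b)-g_Y(b_0)\big)+D(t)\le24\epsilon\quad\text{for all grid scales }t\in[b,\tfrac{1+b}2].
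\end{equation}
Together with~\eqref{e:Da} this implies, for the same $t$,
\begin{equation}\label{e:full}
g_Y(b)-g_Y(b_0)\le13\epsilon,\qquad\int_{[b,t]\cap\{R\ge25\epsilon\}}(1-d_Y)\le25\epsilon.
\end{equation}
The derivation of~\eqref{e:Vsmall}, \eqref{e:Dsmall} and~\eqref{e:full} applies equally to $\B^*$, with $X$ and $Y$ exchanged.

\noindent 2. Take $b_0=0$. By~\eqref{e:gstart} and~\eqref{e:full} we have $b<\sigma$. Using~\eqref{e:Dc} with $s=\sigma$ and $t=3\sigma$ in~\eqref{e:Dsmall}, we get
\[
\min\big(g_Y(\sigma),\ g_X(\sigma)-g_Y(3\sigma)\big)\le24\epsilon+o(1).
\]
By~\eqref{e:gstart} this forces $g_Y(3\sigma)\ge\eta-33\epsilon$. Hence
\begin{equation}\label{e:gsym}
g_X(3\sigma)\ge\eta/2,\qquad g_Y(3\sigma)\ge\eta/2.
\end{equation}
From here on we only use information which is symmetric in $X$ and $Y$.

\noindent 3. We claim that
\begin{equation}\label{e:dense}
\int_0^{1/2}(1-d_Y)\le0.01,\qquad\int_0^{1/2}(1-d_X)\le0.01.
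\end{equation}
By symmetry it suffices to treat $Y$. Take $b_0=0$, so that $b\le3\sigma$ by~\eqref{e:full} and~\eqref{e:gsym}. Put
\[
\varphi:=d_Y\ind_{[b,\infty)},\qquad\psi(u):=d_X(u-b+\tfrac3n)\ind_{[0,6\sigma]}(u).
\]
Both functions have integral at least $\eta/3$ over $[0,6\sigma]$. The convolution $\varphi*\psi$ vanishes to the left of $b$, and to the right of $b$ it is at most $R\le1$. So~\eqref{e:full} with $t=\frac12$ gives
\[
\int_0^{1/2}(1-\varphi)(\varphi*\psi)\le50\epsilon.
\]
By~\eqref{e:param}, Lemma~\ref{l:growth} applies with $(6\sigma,\eta/3)$ in place of $(\sigma,\eta)$. This proves~\eqref{e:dense}.

\noindent 4. Now take $b_0=0.2$. By~\eqref{e:full} and~\eqref{e:dense} we have $b\le0.22$. Let $t'\in[0.5,0.6]$. Restricting the integral defining $R(t')$ to $s\in[b,t'-b]$ and using~\eqref{e:dense}, we find $R(t')\ge t'-2b-0.02\ge0.04$. Since $0.6\le\frac{1+b}2$, we may use~\eqref{e:full} with $t=0.6$, which gives $\int_{0.5}^{0.6}(1-d_Y)\le25\epsilon$. Therefore
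\[
V(0.6)-V(0.5)=\int_{0.5}^{0.6}(1-d_Y)-\int_{0.4}^{0.5}d_X\le25\epsilon-0.09.
\]
This contradicts~\eqref{e:Vsmall}.
\end{proof}

\subsection{The energy estimate via cancellation along fibers}\label{s:proof-energy}

It remains to prove Proposition~\ref{p:energy}. We keep the notation of \S\ref{s:energy} and put $j:=nb$. Let $\mathcal Q_k$ be the set of squares of level $k$ which meet $K$; note that $\mathcal Q_j$ has one element. Choose a point $z_Q\in Q\cap K$ in each of these squares, and write $\|\nu\|_k^2:=\sum_{Q\in\mathcal Q_k}\nu(Q)^2$. On $\mathbb R^2$ we use the maximum norm. By~\eqref{e:lambda}, both $\partial_{y_1}G$ and $\partial_{y_2}G$ lie in $[C^{-1},C]$.

\subsubsection{Transversality}

The next lemma is the only place where the nonlinear phase condition is used.

\begin{lemma}\label{l:trans}
There are constants $C_1\ge1\ge c_1>0$ with the following property. Let $z\ne z'\in J_1\times J_2$ and $H(x):=G(x,z)-G(x,z')$. Then $|H'|\le C_1r|z-z'|$ on $[0,1]$. On the set where $|H|\le c_1|z-z'|$, the derivative $H'$ has constant sign and $|H'|\ge c_1r|z-z'|$.
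\end{lemma}

\begin{proof}
We have $H=a_1+a_2$, where $a_i(x)=\int_{y_i'}^{y_i}\lambda(x,y)/\lambda(x,y_0)\,dy$, so that $|a_i|\sim|y_i-y_i'|$. Put
\[
\kappa(x,y):=\partial_x\log\frac{\lambda(x,y)}{\lambda(x,y_0)}=\int_{y_0}^y\partial_x\partial_y\log|\lambda|\,dy.
\]
By the mean value theorem, $a_i'=\kappa_ia_i$, where $\kappa_i$ is a value of $\kappa(x,\cdot)$ on $J_i$. By~\eqref{e:lambda} we have $|\kappa_i|\le Cr$ and $|\kappa_1-\kappa_2|\ge cr$, and the sign of $\kappa_1-\kappa_2$ does not depend on $x$. Now
\[
H'=\kappa_2H+(\kappa_1-\kappa_2)a_1.
\]
This gives the upper bound. If $|H|\le c_1|z-z'|$ with $c_1$ small, then $|a_1|\sim|z-z'|$ and the second term dominates.
\end{proof}

\subsubsection{The cancellation lemma}

We cut $K$ into thin neighborhoods of the fibers of $G(x,\cdot)$, in a way that respects the tree of cells. We then estimate a high moment of the oscillatory integrals over these sets. In the sums below, sets of $\nu$-measure zero are omitted.

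\begin{lemma}\label{l:cancel}
Let $j\le k<\frac{n+j}2$, let $\tau\in\{k-j+2,k-j+3\}$, and put $p:=L^{17}$. There is a function $\ell:[0,1)\times K\to\mathbb Z$ such that
\begin{equation}\label{e:label}
\big|\ell(x,z)-\ell(x,z')-L^k\big(G(x,z)-G(x,z')\big)\big|\le Cn
\end{equation}
and the following holds. For every finite measure $\nu$ on $K$ and every $\xi$ with $\frac12L^k\le|\xi|\le L^{k+1}$,
\begin{equation}\label{e:cancel}
\int\sum_T\nu(T)^{2-p}\Big|\int_Te^{i\xi G(x,z)}\,d\nu(z)\Big|^p\,d\mu_X(x)\le h^{-o(1)}\,\Gamma\,\|\nu\|_k^2,
\end{equation}
where $T$ runs over the level sets of $\ell(x,\cdot)$ and
\[
\Gamma:=\prod_{s=j}^{k-1}\Big(1+\frac{N_Y(s)}{N_X(\tau-s)}\Big).
\]
\end{lemma}

\begin{proof}
1. In this proof $s$ is an integer. Let $x_u$ be the left endpoint of the cell of level $u$ containing $x$. Let $z_s:=z_Q$, where $z\in Q\in\mathcal Q_s$. Define
\[
\ell(x,z):=\sum_{s=j}^{k-1}\big\lfloor L^k\big(G(x_{\tau-s},z_{s+1})-G(x_{\tau-s},z_s)\big)\big\rfloor.
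\]
By Lemma~\ref{l:trans}, replacing $x_{\tau-s}$ by $x$ and removing the integer part changes a term by at most $1+C_1L^krL^{s-\tau}L^{-s}\le C$. The resulting sum telescopes to $L^k(G(x,z_k)-G(x,z_j))$, and $z_j$ does not depend on $z$. This proves~\eqref{e:label}.

For $j\le s\le k$, let $\mathcal P_s(x)$ be the partition of $K$ into the intersections of squares in $\mathcal Q_s$ with level sets of $\ell(x,\cdot)$. If $z,z'$ lie in the same square of level $s$, then the terms of index less than $s$ in $\ell(x,z)$ and $\ell(x,z')$ agree. Hence $\mathcal P_s(x)$ \emph{depends only on the cell of level $\tau-s$ containing $x$}. We write $\mathcal P_s(I)$ when it is constant on $I$.

\noindent 2. Put $\omega_s:=4C_1|\xi|rL^{-s}$. For each set $P$ occurring in these partitions fix a point $z_P\in P$, and put
\[
F_P(x):=\int_Pe^{i\xi(G(x,z)-G(x,z_P))}\,d\nu(z).
\]
For a cell $I$ of level $\tau-s+1$ and $P\in\mathcal P_s(I)$, define
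\[
\|P\|_{s,I}:=\max\Big(\sup_I|F_P|,\ \omega_s^{-1}\sup_I|F_P'|\Big),\qquad W_s(P,I):=\nu(P)^{2-p}\|P\|_{s,I}^p.
\]
By Lemma~\ref{l:trans}, $\|P\|_{s,I}\le\nu(P)$. Let
\[
S_s:=\sum_{I\text{ of level }\tau-s+1}\mu_X(I)\sum_{P\in\mathcal P_s(I)}W_s(P,I).
\]
The left-hand side of~\eqref{e:cancel} is at most $S_j$, and $S_k\le\|\nu\|_k^2$. We will compare $S_s$ with $S_{s+1}$.

Fix $s\in[j,k)$, a cell $I$ of level $\tau-s$ meeting $X$, and $P\in\mathcal P_s(I)$. Then $P$ is a disjoint union of at most $L^2$ sets $P_v\in\mathcal P_{s+1}(I)$, which lie in distinct squares of level $s+1$. Write
\[
F_v:=F_{P_v},\quad z_v:=z_{P_v},\quad M_v:=\|P_v\|_{s+1,I},\quad M:=\sum_vM_v,\quad\Sigma:=\sum_vW_{s+1}(P_v,I).
\]
Let $I'$ run over the $N_X(\tau-s)$ cells of level $\tau-s+1$ in $I$ which meet $X$. We claim that
\begin{equation}\label{e:local}
\frac1{N_X(\tau-s)}\sum_{I'}W_s(P,I')\le
\begin{cases}
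C\big(1+\frac{N_Y(s)}{N_X(\tau-s)}\big)\Sigma,&s<k-\sqrt n,\\[2pt]
L^2\Sigma,&s\ge k-\sqrt n.
\end{cases}
\end{equation}
Summing over $P$ and $I$ with the weights $\mu_X(I)$, and iterating in $s$, we get $S_j\le C^nL^{2\sqrt n+2}\Gamma S_k$. So~\eqref{e:local} implies the lemma.

\noindent 3. We have
\begin{equation}\label{e:sum}
F_P(x)=\sum_ve^{i\xi(G(x,z_v)-G(x,z_P))}F_v(x).
\end{equation}
Thus on $I$
\begin{equation}\label{e:triv}
|F_P|\le M,\qquad|F_P'|\le(\omega_{s+1}+\tfrac14\omega_s)M\le\tfrac12\omega_sM.
\end{equation}
In particular $W_s(P,I')\le W:=\nu(P)^{2-p}M^p$. We may assume that $M>0$. Consider the probability vectors $w_v=M_v/M$ and $q_v=\nu(P_v)/\nu(P)$, and the entropy $\mathcal H=-\sum_vw_v\log w_v$. By Jensen's inequality,
\[
\frac\Sigma W=\sum_vw_v\cdot w_v^{p-1}q_v^{2-p}\ge\exp\Big((p-2)\sum_vw_v\log\frac{w_v}{q_v}-\mathcal H\Big)\ge e^{-\mathcal H}.
\]
Therefore
\begin{equation}\label{e:entropy}
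W\le e^{\mathcal H}\Sigma,
\end{equation}
and $e^{\mathcal H}$ is at most the number of indices $v$. This proves the second case of~\eqref{e:local}.

Assume now that $s<k-\sqrt n$. By~\eqref{e:label},
\begin{equation}\label{e:infiber}
|G(x,z)-G(x,z')|\le CnL^{-k}\le c_1L^{-s-1}\quad\text{for all }z,z'\in P,\ x\in I.
\end{equation}
So for $(y_1,y_2)\in P$, the cell of level $s+1$ containing $y_1$ determines that of $y_2$ up to $C$ choices. There are thus at most $CN_Y(s)$ indices $v$, and
\begin{equation}\label{e:NY}
W\le CN_Y(s)\Sigma.
\end{equation}
This proves~\eqref{e:local} when $\tau-s<0$, since then $N_X(\tau-s)=1$. So we may assume that $|I|=L^{s-\tau}$. Our choices of $\tau$ and $\xi$ then give, for large $L$,
\begin{equation}\label{e:omega}
L^{-4}\le\omega_s|I|\le1.
\end{equation}

Call $v$ \emph{heavy} if $w_v\ge L^{-3}$. Suppose first that $|z_v-z_{v'}|\le20C_1c_1^{-1}L^{-s-1}$ for all heavy $v,v'$. Then there are at most $C$ heavy indices. The other indices contribute at most $L^2\cdot L^{-3}\log L^3$ to $\mathcal H$. So $\mathcal H\le C$, and~\eqref{e:local} follows from~\eqref{e:entropy}.

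\noindent 4. In the remaining case there are heavy $v,v'$ with $|z_v-z_{v'}|>20C_1c_1^{-1}L^{-s-1}$. We show that the set
\[
Z:=\{x\in I\colon|F_P(x)|\ge(1-L^{-16})M\}
\]
has diameter at most $|I|/L$. Assume that $Z$ is nonempty. At a point of $Z$ we have $|F_v|\ge(1-L^{-13})M_v$, by~\eqref{e:sum} and heaviness. By~\eqref{e:omega}, the function $F_v$ varies on $I$ by at most $\omega_{s+1}|I|M_v\le M_v/L$. Hence $|F_v|\ge M_v/2$ and $|(\arg F_v)'|\le2\omega_{s+1}$ on all of $I$. The same holds for $v'$.

The difference of the arguments of the terms $v$ and $v'$ in~\eqref{e:sum} is
\[
\vartheta(x):=\xi\big(G(x,z_v)-G(x,z_{v'})\big)+\arg F_v(x)-\arg F_{v'}(x).
\]
By~\eqref{e:infiber} and Lemma~\ref{l:trans}, the derivative of the first summand has absolute value between $5\omega_{s+1}$ and $\frac14\omega_s$. Thus $\omega_{s+1}\le|\vartheta'|\le\omega_s$ on $I$. By~\eqref{e:omega}, $\vartheta$ varies by at most $1$ on $I$, and $|\vartheta'|\ge L^{-5}/|I|$.

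Each of the two terms has modulus at least $\frac12L^{-3}M$. Consequently
\[
|F_P(x)|\le M-cL^{-3}M\operatorname{dist}(\vartheta(x),2\pi\mathbb Z)^2,
\]
and so $\operatorname{dist}(\vartheta,2\pi\mathbb Z)\le CL^{-13/2}$ on $Z$. It follows that $Z$ has diameter at most $CL^{-3/2}|I|\le|I|/L$.

Thus $Z$ meets at most two of the cells $I'$. For each of the others, \eqref{e:triv} gives $\|P\|_{s,I'}\le(1-L^{-16})M$, and hence $W_s(P,I')\le e^{-L}W$ by the choice of $p$. So $\sum_{I'}W_s(P,I')\le3W$. Together with~\eqref{e:NY} this proves~\eqref{e:local}.
\end{proof}

\subsubsection{Passing from one scale to the next}

\begin{proof}[Proof of Proposition~\ref{p:energy}]
For integer $k$ we abbreviate $\E_{k/n}$ to $\E^{k}$, and we let $\Lambda_k$ be the best constant in $\E^k(\nu)\le\Lambda_k\|\nu\|_k^2$. Note that $\Lambda_j\le1$, so $D(b)\ge0$. In Steps 1 and 2 we fix $k$ with $j\le k<\frac{n+j}2$.

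\noindent 1. We first show that
\begin{equation}\label{e:rec1}
\Lambda_{k+1}\le CN_Y(k)\Lambda_k.
\end{equation}
Let $\tilde\nu$ assign the mass $(\sum_{Q'\subset Q}\nu(Q')^2)^{1/2}$ to $z_Q$ for each $Q\in\mathcal Q_k$, where $Q'\in\mathcal Q_{k+1}$. Then $\|\tilde\nu\|_k=\|\nu\|_{k+1}$. Fix $x$, and call two squares in $\mathcal Q_{k+1}$ related if they contain points of $K$ at which the values of $G(x,\cdot)$ differ by at most $L^{-k-1}$. Each square in $\mathcal Q_{k+1}$ is related to at most $CN_Y(k)$ squares inside a given element of $\mathcal Q_k$. By Schur's test, for $Q_1,Q_2\in\mathcal Q_k$ the pairs $(z,z')\in Q_1\times Q_2$ contribute at most $CN_Y(k)\tilde\nu(Q_1)\tilde\nu(Q_2)$ to the integrand of $\E^{k+1}(\nu)$. They contribute nothing unless $|G(x,z_{Q_1})-G(x,z_{Q_2})|\le CL^{-k}$. By~\eqref{e:doubling}, $\E^{k+1}(\nu)\le CN_Y(k)\E^k(\tilde\nu)$, which is~\eqref{e:rec1}.

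\noindent 2. Next, with $\Gamma$ as in Lemma~\ref{l:cancel} for either choice of $\tau$, we show that
\begin{equation}\label{e:rec2}
\Lambda_{k+1}\le CL^{-1}N_Y(k)^2\Lambda_k+h^{-o(1)}\Gamma.
\end{equation}
Fix an even function $\phi\ge0$ in $C_{\mathrm c}^\infty((-1,1))$ such that $\Phi(w):=\int e^{iw\theta}\phi(\theta)\,d\theta\ge\ind_{[-1,1]}(w)$ for all $w$. Then
\[
\E^{k+1}(\nu)\le\iiint\Phi\big(L^{k+1}(G(x,z)-G(x,z'))\big)\,d\nu(z)\,d\nu(z')\,d\mu_X(x).
\]
Using a smooth cutoff at scale $1/L$, write $\phi=\phi_0+\phi_1$ with $\phi_0,\phi_1\ge0$ even, $\phi_0$ supported in $|\theta|\le\frac1L$, and $\phi_1$ supported in $\frac1{2L}\le|\theta|\le1$. The corresponding parts of $\Phi$ satisfy
\[
|\Phi_0(w)|\le CL^{-1}(1+|w|/L)^{-2},\qquad|\Phi_1(w)|\le C_L(1+|w|)^{-4}.
\]
By~\eqref{e:doubling}, the contribution of $\Phi_0$ is at most
\[
CL^{-1}\E^k(\nu)\le CL^{-1}N_Y(k)^2\Lambda_k\|\nu\|_{k+1}^2.
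\]

To estimate the contribution of $\Phi_1$, put $T_i:=\{z\in K\colon\ell(x,z)=i\}$ and $U_i(\xi):=\int_{T_i}e^{i\xi G(x,z)}\,d\nu(z)$. These depend on $x$. By~\eqref{e:label} and~\eqref{e:doubling},
\begin{equation}\label{e:tubes}
\int\sum_i\nu(T_i)^2\,d\mu_X\le C_Ln\,\E^{k+1}(\nu).
\end{equation}
Let $C_2$ be the constant in~\eqref{e:label}. If $|i-i'|>2C_2n$, then on $T_i\times T_{i'}$ the integrand is at most $C_L|i-i'|^{-4}$. By~\eqref{e:tubes}, all such pairs together contribute at most $C_Ln^{-2}\E^{k+1}(\nu)$. For any $i,i'$, the integral over $T_i\times T_{i'}$ equals $\int\phi_1(\theta)\,U_i\overline{U_{i'}}(L^{k+1}\theta)\,d\theta$. So the pairs with $|i-i'|\le2C_2n$ contribute at most
\[
Cn\sup_{\frac12L^k\le|\xi|\le L^{k+1}}\int\sum_i|U_i(\xi)|^2\,d\mu_X.
\]
Now
\[
|U_i|^2\le n^{-3}\nu(T_i)^2+n^{3p}\nu(T_i)^{2-p}|U_i|^p.
\]
By~\eqref{e:tubes} and Lemma~\ref{l:cancel}, the whole contribution of $\Phi_1$ is at most
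\[
C_Ln^{-1}\E^{k+1}(\nu)+h^{-o(1)}\Gamma\|\nu\|_{k+1}^2.
\]
For large $n$ the first term is absorbed in the left-hand side, and~\eqref{e:rec2} follows.

\noindent 3. Let $t'\in[\frac kn,\frac{k+1}n]$. The functions $d_X,d_Y$ are constant between consecutive grid scales. So $nR(t')$ exceeds by at most $1$ a convex combination of the two sums
\[
\sum_{s=j}^{k-1}\log_L\min\big(N_Y(s),N_X(\tau-s)\big),\qquad\tau\in\{k-j+2,k-j+3\}.
\]
Since $1+N_Y/N_X\le2N_Y/\min(N_Y,N_X)$, one of the two choices of $\tau$ gives
\[
\Gamma\le h^{R(t')-g_Y(k/n)+g_Y(b)-o(1)}.
\]
Put $D_k:=D(k/n)+C'(k-j)/(n\log L)$ with a large constant $C'$. Then $D_k=D(k/n)+o(1)$ and $D_j\ge0$. The inequalities~\eqref{e:rec1} and~\eqref{e:rec2} become
\[
D_{k+1}\ge D_k,\qquad D_{k+1}\ge\min\Big(D_k+\int_{k/n}^{(k+1)/n}(1-d_Y),\ R(t')-o(1)\Big)
\]
for every $t'\in[\frac kn,\frac{k+1}n]$. The $o(1)$ error occurs only in the second entry of the minimum, so it does not accumulate under iteration. To get~\eqref{e:Da}, use the second inequality for those $k$ for which $[\frac kn,\frac{k+1}n]$ meets $\{R\ge\varrho\}$, and the first inequality for the others. To get~\eqref{e:Db}, use the second inequality with $t'=\frac{k+1}n$ for all $k$, together with $R(b)=0$.

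\noindent 4. The estimate~\eqref{e:Dc} follows from Kaufman's argument~\cite{Ka}. Consider first the pairs with $|z-z'|\le h^s$. For fixed $x$, if $z$ lies in a given square of level $nt$ and $|G(x,z)-G(x,z')|\le h^t$, then $z'$ lies in one of $Ch^{g_Y(s)-g_Y(t)}$ such squares. By Schur's test these pairs contribute at most $Ch^{g_Y(s)-g_Y(t)}\|\nu\|_{nt}^2$ to $\E_t(\nu)$.

If $|z-z'|>h^s$, then $h^t\le c_1|z-z'|$. By Lemma~\ref{l:trans}, the set of $x$ with $|G(x,z)-G(x,z')|\le h^t$ is an interval of length at most $C_Lh^{t-s-b}$. Its $\mu_X$-measure is at most $C_Lh^{g_X(t-s-b)}$. Since $\nu(K)^2\le h^{-2g_Y(t)}\|\nu\|_{nt}^2$, these pairs contribute at most $C_Lh^{g_X(t-s-b)-2g_Y(t)}\|\nu\|_{nt}^2$. Comparing the two bounds with~\eqref{e:D} gives~\eqref{e:Dc}.
\end{proof}

\begin{thebibliography}{OWY26}

\bibitem[Bor16]{Bor} D.~Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

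\bibitem[Bou03]{Bo03} J.~Bourgain, \emph{On the Erd\H os--Volkmann and Katz--Tao ring conjectures}, Geom. Funct. Anal. \textbf{13} (2003), 334--365.

\bibitem[Bou10]{Bo10} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem[BD17]{BD17} J.~Bourgain and S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017), 744--771.

\bibitem[BD18]{BD18} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem[CD26a]{CD} A.~Cohen and S.~Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.

\bibitem[CD26b]{CD2} A.~Cohen and S.~Dyatlov, \emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261; first version titled \emph{A $1/64$ spectral gap for surfaces with $\delta=1/2$}.

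\bibitem[DJ18]{DJ} S.~Dyatlov and L.~Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE \textbf{11} (2018), 1457--1485.

\bibitem[DZ16]{DZ} S.~Dyatlov and J.~Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem[GSW19]{GSW} L.~Guth, N.~Solomon, and H.~Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem[JN12]{JN} D.~Jakobson and F.~Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012), 352--368.

\bibitem[Kau68]{Ka} R.~Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968), 153--155.

\bibitem[OWY26]{OWY} W.~O'Regan, S.~Wu, and G.~Yi, \emph{Two-ends Furstenberg inequality for transversal families and applications to Fourier decay}, arXiv:2607.08461.

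\bibitem[Orp24]{Or} T.~Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.

\bibitem[OS26]{OS} T.~Orponen and P.~Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem[Shm23]{Sh} P.~Shmerkin, \emph{A non-linear version of Bourgain's projection theorem}, J. Eur. Math. Soc. \textbf{25} (2023), 4155--4204.

\bibitem[Tao18]{Tao} T.~Tao, \emph{An inverse theorem for an inequality of Kneser}, Proc. Steklov Inst. Math. \textbf{303} (2018), 193--219; arXiv:1711.04337.

\bibitem[TVV98]{TVV} T.~Tao, A.~Vargas, and L.~Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998), 967--1000.

\end{thebibliography}

\end{document}
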